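\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand\N{{\mathbb N}}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\T{{\mathbb T}}
\newcommand\E{{\mathbb E}}
\newcommand\eps{\varepsilon}
\newcommand\Tr{{\rm Tr}}
\newcommand\bx{{\bf x}}
\newcommand\Gg{{\cal G}}
\newcommand\Hh{{\cal H}}
\newcommand\Ww{{\cal W}}
\newcommand\Dd{{\cal D}}
\newcommand\Ee{{\cal E}}
\newcommand\Pp{{\cal P}}
\newcommand\Ll{{\cal L}}
\newcommand\tD{{\widetilde D}}
\renewcommand\rho\varrho
\renewcommand\kappa\varkappa
\newtheorem{thm}{THEOREM}
\newtheorem{cor}{COROLLARY}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title{\bf THE PRESSURE OF A DILUTE FERMI GAS\\ TO ALL ORDERS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spin $1/2$ fermions in three dimensions with a repulsive interaction of finite range, which may have a hard core. We prove that the pressure has an asymptotic expansion to all orders in the scattering length and its logarithm. The error bounds hold uniformly for all fugacities $0<z\le\infty$. The first three corrections contain no logarithms and are determined by two-body scattering. We also show that, with the scattering length replaced by the second virial coefficient, the leading correction is valid at every temperature, with the optimal relative error $a\rho^{1/3}$.
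\end{abstract}

\section{Introduction and Main Results}

The equation of state of a dilute quantum gas is expected to be given, to any accuracy, by a low density expansion. For the repulsive Fermi gas the first terms were derived in 1957 by Huang, Lee and Yang \cite{HY,LY}, and at zero temperature formal calculations have reached the fourth order \cite{HF,WDS}. Two features make such expansions hard to justify: the interaction is not weak, and the excitation spectrum has no gap.

The leading correction to the ground state energy was established by Lieb, Seiringer and Solovej \cite{LSS}. Seiringer \cite{S} extended it to positive temperature. In the notation introduced below, he proved that
\begin{equation}\label{old}
\big|P-P_0+2\pi a\rho_0^2\big|\le C_\alpha(z)\,a\rho_0^2\big(a\rho_0^{1/3}\big)^\alpha\,,\qquad \alpha<1/33\,,
\end{equation}
where $C_\alpha(z)$ is bounded as long as the fugacity $z$ stays away from zero. At zero temperature the error was improved in \cite{FGHP,G}, and the second order formula of Huang and Yang was proved for square integrable potentials by Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS1,GHNS2}. Chen, Wu and Zhang \cite{CWZ} obtained the second order term of the pressure for smooth potentials and $T\lesssim\rho_0^{5/6+\delta}$. This is far below the Fermi temperature, so that the coefficient is still that of the ground state. The spin-polarized gas is treated in \cite{LS}.

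In this paper we replace (\ref{old}) by an expansion to all orders, under the hypotheses on the interaction made in \cite{S}, and we remove the restriction on the fugacity.

\bigskip
We now describe the model. In units with $\hbar=2m=k_{\rm B}=1$, the Hamiltonian on the Fock space of spin $1/2$ fermions in a cube of side $L$ is $H=\bigoplus_N H_N$, with
\[
H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(\bx_i-\bx_j)\,.
\]
The potential $v:\R^3\to[0,\infty]$ is measurable and radial, vanishes for $|\bx|>R_0$, and has scattering length $a>0$. The operator is defined by its quadratic form, that is, as the monotone limit of the operators with potential $\min\{v,n\}$. The pressure is
\[
P(\beta,\mu)=\lim_{L\to\infty}\frac1{\beta L^3}\ln\Tr\,e^{-\beta(H-\mu\hat N)}\,.
\]
With $z=e^{\beta\mu}$, the pressure and the density of the ideal gas are
\[
P_0=\frac2{(2\pi)^3\beta}\int_{\R^3}dp\,\ln\big(1+ze^{-\beta p^2}\big)\,,\qquad \rho_0=\partial_\mu P_0\,.
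\]
The value $z=\infty$ stands for the limit $T=1/\beta\to0$ at fixed $\mu>0$. The typical wave length of a particle and our small parameter are
\begin{equation}
\ell=\max\{\mu,1/\beta\}^{-1/2}\,,\qquad \eps=a/\ell\,.
\end{equation}
In the regime of (\ref{old}), $\eps$ is comparable to $a\rho_0^{1/3}$. Constants may depend on $v$, but are unchanged by the scaling $v\mapsto t^2v(t\,\cdot)$.

We define the effective range $r_{\rm e}$ and the $p$-wave scattering length $a_p$ through the phase shifts of $-2\Delta+v$ at energy $2k^2$, by $k\cot\delta_0=-1/a+\frac12r_{\rm e}k^2+O(k^4)$ and $\delta_1=-\frac13a_p^3k^3+O(k^5)$. We also put
\[
G(\tau,\bx)=\int\frac{dp}{(2\pi)^3}\,\frac{e^{ip\bx-\tau(p^2-\mu)}}{1+ze^{-\beta p^2}}
\]
and
\begin{multline}\label{P2}
P_2=8\pi^2\rho_0^2\,\partial_\mu\rho_0\\
+32\pi^2\lim_{t\to0}\bigg[\int_t^{\beta-t}\!d\tau\int d\bx\,G(\tau,\bx)^2G(\beta-\tau,\bx)^2-\frac{\rho_0^2}{(8\pi)^{3/2}t^{1/2}}\bigg]\,.
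\end{multline}

\begin{thm}\label{T1}
There are $\eps_0>0$, integers $k_j\ge0$ and continuous functions $c_{jk}$ on $[0,\infty]$ such that, for every $N\ge1$, all $\eps\le\eps_0$ and all $z\in(0,\infty]$,
\begin{equation}\label{main}
\bigg|P-P_0-a\rho_0^2\sum_{j=0}^{N-1}\sum_{k=0}^{k_j}c_{jk}(z)\,\eps^j(\ln\eps)^k\bigg|\le C_N\,a\rho_0^2\,\eps^N|\ln\eps|^{k_N}\,.
\end{equation}
The constant $C_N$ does not depend on $z$. Moreover $k_0=k_1=k_2=0$, and
\begin{equation}\label{third}
P=P_0-2\pi a\rho_0^2+a^2P_2+a^3P_3-\frac{3\pi}4\big(a^2r_{\rm e}+6a_p^3\big)\rho_0P_0+O\big(a\rho_0^2\eps^3|\ln\eps|^{k_3}\big)\,,
\end{equation}
where $P_3=P_3(\beta,\mu)$ does not depend on $v$.
\end{thm}

In particular, (\ref{old}) holds with $\alpha=1$. This exponent is optimal: since $P_2$ does not depend on $v$, comparison with \cite{CWZ} gives $P_2=\big(4-\frac{12}{35}(11-2\ln2)\big)\mu^{1/2}\rho_0^2\neq0$ at $T=0$.

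A dilute gas can also be so hot that $\ell\lesssim a$. As pointed out in \cite{S}, the term $2\pi a\rho_0^2$ cannot be correct in the classical limit. Its substitute involves the second virial coefficient
\[
B(\beta)=\frac{2(2\pi\beta)^{3/2}}\beta\,(\Tr_++3\,\Tr_-)\big(e^{2\beta\Delta}-e^{\beta(2\Delta-v)}\big)\,,
\]
where $\Tr_\pm$ are the traces over the even and the odd functions in $L^2(\R^3)$. Both traces are non-negative, and $P-P_0=-B\rho_0^2+O(z^3)$ as $z\to0$ at fixed $\beta$. The Beth--Uhlenbeck formula \cite{BU} says that angular momentum $l$ contributes $-\frac{2l+1}\pi\int_0^\infty\delta_l'(k)e^{-2\beta k^2}dk$ to the trace. Hence, for $\beta\gg a^2$,
\begin{equation}\label{BU}
B(\beta)=2\pi a+\frac{3\pi}{4\beta}\Big(a^2r_{\rm e}+6a_p^3-\frac23a^3\Big)+O\big(a^5/\beta^2\big)\,.
\end{equation}

\begin{thm}\label{T2}
There are $c,C>0$ such that, for all $\beta\in(0,\infty]$ and $\mu\in\R$ with $a^3\rho_0\le c$,
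\begin{equation}\label{allT}
\big|P-P_0+B(\beta)\rho_0^2\big|\le C\,B(\beta)\rho_0^2\;a\rho_0^{1/3}\,.
\end{equation}
\end{thm}

Theorem~\ref{T1} also yields the first correction to the density. It was anticipated in \cite{S}, and proved in \cite{CWZ} in the regime considered there.

\begin{cor}\label{C1}
The right and left derivatives $\rho_\pm$ of $P$ with respect to $\mu$ satisfy $\rho_\pm=\rho_0-4\pi a\rho_0\,\partial_\mu\rho_0+o(\eps)\rho_0$ as $\eps\to0$, uniformly in $z\in(0,\infty]$.
\end{cor}

We add two remarks on the scope of these results.
\begin{itemize}
\item {\it All temperatures:} If $a^3\rho_0$ is small, then either $\eps\le(a^3\rho_0)^{1/6}$ or $z(1+\eps^3)\le C(a^3\rho_0)^{1/2}$. In the first case Theorem~\ref{T1} applies. In the second the fugacity series converges geometrically at that rate (Subsect.~\ref{ssint}). The pressure is thus expanded to any power of $a^3\rho_0$ at every temperature.
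\item {\it What is not claimed:} We do not assert that the series converges. We do not evaluate $P_3$ in closed form, and we do not determine $k_j$ for $j\ge3$.
\end{itemize}

The proof is organized as follows. Section~\ref{prelim} contains preliminaries. In Section~\ref{cut} we start from Ginibre's loop representation \cite{Gi} and cut the Brownian paths. This turns the gas, exactly, into a weakly interacting Grassmann field. The main point is Lemma~\ref{tree}, a version of Penrose's tree-graph inequality \cite{Pe} that gains a factor $3/4$ per unit of time and therefore tolerates $\mu>0$.

In Section~\ref{IR} we show that perturbation theory for this field is asymptotic down to temperatures that are arbitrary powers of the coupling. We use Polchinski's flow equation \cite{Po,Sa} and keep the Fermi surface fixed, as in \cite{FT}. In three dimensions it is difficult to go beyond perturbation theory by decomposing the Fermi surface into sectors (see \cite{DMR}). We use operator norms instead, and remove the interaction by a change of variables of finite order. The realization of Grassmann fields as bounded operators is taken from \cite{OS,ABDG}, and it is combined with a truncated flow equation in \cite{DFG}. Our change of variables is a fermionic version of the heat flow map of \cite{KM}; compare also \cite{Lu}.

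In Section~\ref{UV} we expand each term of perturbation theory in $1/\ell$ and $\ln\ell$. Theorem~\ref{T1} is proved in Section~\ref{together}, and Theorem~\ref{T2} and Corollary~\ref{C1} in Section~\ref{last}.

\section{Preliminaries}\label{prelim}

\subsection{Scaling and Finite Size Effects}

By scaling,
\[
f(\eps,z)=\ell^5(P-P_0)\,,\qquad \hat\rho(z)=\ell^3\rho_0\,,\qquad \hat P(z)=\ell^5P_0
\]
depend only on the indicated variables, and we are free to choose the unit of length. The pressure is jointly convex and increasing in $(T,\mu)$, and $0\le P\le P_0$. In units with $\ell=1$ it is therefore Lipschitz in $T$ and $\mu$, uniformly in $v$. The same holds in a cube with Dirichlet conditions. In particular $f$ is continuous, and
\begin{equation}\label{lipT}
|f(\eps,z)-f(\eps,\infty)|\le C/\ln z\qquad(z\ge e)\,.
\end{equation}
Let $Z^L$ be the partition function on the torus of side $L$, with periodized potential, and let $P^L=(\beta L^3)^{-1}\ln Z^L$.

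\begin{lem}\label{size}
If $\ell=1$, $R_0\le1$ and $L$ is large, then $|P^L-P|\le CL^{-1/2}$.
\end{lem}

\begin{proof}
Let $P_{\rm D}^l$ be the pressure in a Dirichlet cube of side $l$. Separating cubes by corridors of width $1$ gives $P\ge(1+1/l)^{-3}P^l_{\rm D}$ and $P^L\ge(1-1/L)^3P_{\rm D}^{L-1}$.

Conversely, cover space by cubes of side $l$ centered on a lattice of spacing $l-l^{1/2}$. Choose functions $j_\alpha$ supported in them with $\sum j_\alpha^2=1$ and $\sum|\nabla j_\alpha|^2\le C/l$. The map $\phi\mapsto(j_\alpha\phi)_\alpha$ lifts to an isometry from the Fock space into the tensor product of the Fock spaces of the cubes. By the IMS formula and $v\ge0$, it pulls the sum of the Dirichlet Hamiltonians back to a form that is at most $H+C\hat N/l$. The min-max principle gives
\[
P\le(1+Cl^{-1/2})P_{\rm D}^l(\beta,\mu+C/l)\le P_{\rm D}^l+Cl^{-1/2}\,.
\]
Hence $|P^l_{\rm D}-P|\le Cl^{-1/2}$. The same upper bound holds for $P^L$ if $L=2(l-l^{1/2})$, and the lemma follows.
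\end{proof}

\subsection{Grassmann Variables as Operators}\label{ssgr}

Let $\Gg$ be a Grassmann algebra with generators $\xi_\alpha$ and left derivatives $\partial_\alpha$. We declare the monomials orthonormal and let $F\in\Gg$ act on $\Gg$ by left multiplication, so that the $\xi_\alpha$ are creation operators. We write $\|F\|$ for the operator norm. If the generators come in pairs $\xi_i,\bar\xi_i$, the unit vector
\begin{equation}\label{pair}
\Omega=\prod_i\big(\cos t_i+\sin t_i\,\xi_i\bar\xi_i\big)
\end{equation}
defines a functional $\langle\Omega,F\Omega\rangle$. It is the Gaussian expectation with covariance $\langle\xi_i\bar\xi_j\rangle=\frac12\delta_{ij}\sin2t_i$.

From now on the units are such that $\beta\ge2$ is an integer. Let $\T=(\Z/\beta\Z)\times(\R/L\Z)^3$, with points $x=(\tau,\bx)$ and $\int dx=\sum_\tau\int d\bx$. Fields on $\T$ are antiperiodic in $\tau$. Their momenta are $k=(\omega,p)$, with $\omega\in\frac\pi\beta(2\Z+1)$ modulo $2\pi$ and $p\in\frac{2\pi}L\Z^3$. For a Fourier multiplier $D$ with summable symbol, $\E_D$ is the Gaussian expectation with $\E_D\,\psi_s(x)\bar\psi_{s'}(y)=\delta_{ss'}D(x-y)$. Using (\ref{pair}) with $t_i=\pi/4$ and one pair for each momentum and spin, we realize the fields as operators such that
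\begin{equation}\label{gram}
|\E_DF|\le\|F\|\,,\qquad\|\psi_s(x)\|^2=\|\bar\psi_s(x)\|^2=\frac2{\beta L^3}\sum_k|D(k)|\,.
\end{equation}
Identities for polynomials thus extend to norm convergent power series in the fields. We shall use the addition of independent fields, and the formula
\begin{equation}\label{shift}
\E_D\big[e^{\bar\psi Q\psi}F\big]=\det(1-QD)\,\E_{D'}F\,,\qquad 1/D'=1/D-Q\,.
\end{equation}

The next lemma is a nonlinear version of the identity $\|\sum c_\alpha\xi_\alpha\|^2=\sum|c_\alpha|^2$.

\begin{lem}\label{poin}
If $\Gg$ is finitely generated and $F\in\Gg$ is odd, of degree at most $d$, then
\[
\|F\|^2\le C_d\,\Big\|\sum_\alpha(\partial_\alpha F)^*(\partial_\alpha F)\Big\|\,,
\]
with $C_d$ independent of the number of generators.
\end{lem}

\begin{proof}
Averaging over $\xi_\alpha\mapsto e^{it}\xi_\alpha$ extracts the homogeneous parts of $F$ without increasing the right side. So let $F$ be homogeneous of odd degree $d$. Put $X_k=\sum_{|I|=k}(\partial_IF)(\partial_IF)^*$, the sum running over sets of indices. Normal ordering gives
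\[
F^*F=\sum_{k=0}^d(-1)^{d-k}X_k\,,\qquad X:=\sum_\alpha(\partial_\alpha F)^*(\partial_\alpha F)=\sum_{k=1}^d(-1)^{d-k}kX_k\,.
\]
For $0\le t\le1$, substitute $t\xi_\alpha+(1-t^2)^{1/2}\xi_\alpha'$ for $\xi_\alpha$ and take the vacuum expectation in the new modes. This is a $*$-homomorphism followed by a compression, hence a contraction, and it multiplies $X_k$ by $t^{2(d-k)}$. Polynomial interpolation in $t$ gives $\|X_k\|\le C_d\|X\|$ for $k\ge1$. Since $d$ is odd, the term $k=0$ in $F^*F$ is $-FF^*\le0$ and can be dropped.
\end{proof}

\section{Reduction to a Weak Interaction}\label{cut}

\subsection{Cutting the Paths}

A {\it piece} $\pi$ is a path in the spatial torus over one time interval $[\tau,\tau+1]$, $\tau\in\Z/\beta\Z$. A {\it chain} $\gamma$ is a path made of $|\gamma|\ge1$ consecutive pieces. It is either {\it open}, or it is a {\it loop}, in which case it is closed and $|\gamma|\in\beta\N$. We define a measure on open chains and on loops, respectively, by
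\[
\nu(d\gamma)=e^{\mu|\gamma|}\,dx\,dW_x\,,\qquad
\nu(d\gamma)=2(-1)^{1+|\gamma|/\beta}\,\frac{e^{\mu|\gamma|}}{|\gamma|}\,dx\,dW_{x,x}\,,
\]
summed over $|\gamma|$. Here $x\in\T$ is the starting point, $W_x$ is Wiener measure with generator $\Delta$, and $W_{x,x}$ is the unnormalized bridge measure.

For pieces over the same time interval put $\varphi(\pi,\pi')=1-\exp(-\int v(\pi(t)-\pi'(t))dt)$, and put $\varphi=0$ otherwise. For a finite set $S$ of pieces let $I(S)=\prod(1-\varphi(\pi,\pi'))$, the product running over the pairs in $S$. For $\mu<0$ the Feynman--Kac formula gives \cite{Gi}
\begin{equation}\label{gin}
Z^L=\sum_{n\ge0}\frac1{n!}\int_{\rm loops}\prod_{i=1}^n\nu(d\gamma_i)\;I(\gamma_1\cup\dots\cup\gamma_n)\,.
\end{equation}
We fix $\theta=1/4$ and $\kappa=1-\theta=3/4$, and write
\begin{equation}\label{defF}
I(\Pi)=\sum_{S\subset\Pi}\theta^{|\Pi\setminus S|}F(S)\,,\qquad F(\Pi)=\sum_{S\subset\Pi}(-\theta)^{|\Pi\setminus S|}I(S)\,.
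\end{equation}
The pieces in $\Pi\setminus S$ in the first sum are called {\it cut}. They do not interact. The connected functions $F^{\rm T}$ are defined by writing $F(\gamma_1\cup\dots\cup\gamma_n)$ as the sum, over partitions of the set of chains, of the products of $F^{\rm T}$ over the blocks. We define $I^{\rm T}$ in the same way, and put $\varphi(\gamma,\gamma')=\sum_{\pi\in\gamma,\pi'\in\gamma'}\varphi(\pi,\pi')$.

\begin{lem}\label{tree}
We have $|F(\Pi)|\le\kappa^{|\Pi|}$ and, with ${\cal T}$ running over the trees on $\{1,\dots,n\}$,
\[
|F^{\rm T}(\gamma_1,\dots,\gamma_n)|\le\kappa^{\sum_i|\gamma_i|-2(n-1)}\sum_{\cal T}\prod_{ij\in{\cal T}}\varphi(\gamma_i,\gamma_j)\,.
\]
The same bounds hold for $I$ and $I^{\rm T}$ with $\kappa$ replaced by $1$.
\end{lem}

\begin{proof}
Join each pair of pieces by an edge, independently, with probability $\varphi(\pi,\pi')$. Both $F$ and $F^{\rm T}$, as well as the tree sum, are affine in each $\varphi(\pi,\pi')$. It therefore suffices to treat a fixed graph, for which $I(S)$ is the indicator that $S$ contains no edge.

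Let $\pi\in\Pi$ have the set of neighbors ${\cal N}$, and $d=|{\cal N}|$. Distinguishing whether $\pi\in S$, we get
\[
F(\Pi)=-\theta F(\Pi\setminus\pi)+(-\theta)^dF(\Pi\setminus(\pi\cup{\cal N}))\,.
\]
For $d=0$ this equals $\kappa F(\Pi\setminus\pi)$. For $d\ge1$, induction bounds it by $\kappa^{|\Pi|}(\theta/\kappa+\theta^d/\kappa^{d+1})\le\frac79\kappa^{|\Pi|}$. This proves the first bound.

To obtain $F^{\rm T}$, write $I(S)=\prod_e(1-1_{e\subset S})$ in (\ref{defF}), expand the product over the edges $e$ between different chains, and keep the sets of edges that connect all $n$ chains. Order the edges, and group these sets according to their minimal spanning tree ${\cal T}$, each chain being one vertex. The group of ${\cal T}$ consists of ${\cal T}$ together with an arbitrary subset of a certain set of further edges. Summing over the group gives
\[
(-1)^{n-1}\sum_{S\supset S_0}(-\theta)^{|\Pi\setminus S|}I'(S)\,,
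\]
where $S_0$ is the set of the at most $2(n-1)$ end points of ${\cal T}$, and $I'$ belongs to a subgraph. Let ${\cal N}$ be the set of neighbors of $S_0$ in this subgraph, and $F'$ its function (\ref{defF}). The sum is either zero or $(-\theta)^{|{\cal N}|}F'(\Pi\setminus(S_0\cup{\cal N}))$. By the first bound its modulus is at most $\kappa^{|\Pi|-|S_0|}$. For $I^{\rm T}$ only $S=\Pi$ occurs, and each tree contributes at most $1$.
\end{proof}

\subsection{Integration over the Paths}\label{ssint}

Lift a piece $\pi$ to $\R^3$ and stop it each time it has moved by $R_0$ since the previous stop. Let $n(\pi)$ be the number of stops and $d(\pi)$ the maximal distance from the starting point. We measure the size of pieces and chains by
\[
\zeta(\pi)=1+\min\{R_0,1\}^2n(\pi)+\frac{d(\pi)}{\max\{R_0,1\}}\,,\qquad\zeta(\gamma)=\sum_{\pi\in\gamma}\zeta(\pi)\,,
\]
and put $\eta=R_0+R_0^3$.

\begin{lem}\label{mayer}
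If $|e^\mu|\kappa\le4/5$ and $L\ge1$, then, with absolute constants $c,C>0$,
\[
\frac1{n!}\int\prod_{i=1}^n|\nu|(d\gamma_i)\,e^{c\zeta(\gamma_i)}\,|F^{\rm T}(\gamma_1,\dots,\gamma_n)|\le\beta L^3\,C^n\eta^{n-1}\,.
\]
The same holds for $I^{\rm T}$ if $|e^\mu|\le4/5$.
\end{lem}

\begin{proof}
The times between stops are independent copies of $R_0^2t_*$, with $t_*$ the exit time from the unit ball. For $R_0\le1$, Chebyshev's inequality gives
\[
{\rm Prob}\big(R_0^2n\ge y\big)\le e^{(1-c'y)/R_0^2}\le e^{1-c'y}\qquad(c'y\ge1)\,,
\]
where $e^{-c'}$ is the mean of $e^{-t_*}$. For $R_0\ge1$, $n$ is stochastically smaller than for $R_0=1$. So for small $c$ the mean of $e^{4c\zeta(\pi)}$ is at most $1.1$, and
\begin{equation}\label{one}
\int|\nu|(d\gamma)\,\kappa^{|\gamma|}e^{2c\zeta(\gamma)}\le C\beta L^3\,.
\end{equation}
For a loop, one sees this by splitting it into two open chains and using $2e^{2c(\zeta+\zeta')}\le e^{4c\zeta}+e^{4c\zeta'}$. The chain without a weight then integrates to a bounded heat kernel.

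The set of $\bx$ with $\varphi(\pi,\pi'+\bx)\ne0$ is covered by $1+n(\pi)+n(\pi')$ balls of radius $3R_0$. Therefore
\begin{equation}\label{saus}
\int_\T dx\,\varphi(\gamma,\gamma'+x)\le C\eta\,\zeta(\gamma)\zeta(\gamma')\,.
\end{equation}
Apply Lemma~\ref{tree} and integrate over the relative translations of the chains. A tree with degrees $d_i$ gives $(C\eta)^{n-1}\prod\zeta(\gamma_i)^{d_i}$. Now use $\zeta^d\le d!\,c^{-d}e^{c\zeta}$, (\ref{one}), and Cayley's formula, which implies $\sum_{\cal T}\prod d_i!\le C^nn!$.
\end{proof}

As a first consequence, take $\beta=2$. Then
\begin{equation}\label{fug}
\ln Z^L=\sum_{n\ge1}\frac1{n!}\int_{\rm loops}\prod_{i=1}^n\nu(d\gamma_i)\,I^{\rm T}(\gamma_1,\dots,\gamma_n)
\end{equation}
whenever the series converges absolutely. For $|z|\le1/2$ its $n$-th term is at most $L^3(C|z|)^n\eta^{n-1}$. Hence $P$ is analytic for $|z|<c/(1+\eta)$. Also, for small $\eps$, the function $f(\eps,\cdot)$ is analytic and uniformly bounded in $|z|<1/2$, with a double zero at the origin.

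\subsection{The Grassmann Representation}

Let $w(k)=e^{-i\omega+\mu-p^2}$ be the free propagator for one piece, and
\begin{equation}\label{defD}
D=\theta w\,\frac{1-\kappa w}{1-w}\,.
\end{equation}
For an open chain from $x$ to $y$ put $[\gamma]=\sum_s\bar\psi_s(y)\psi_s(x)$, and put $[\gamma]=1$ for a loop. For $n\ge1$ define
\begin{equation}\label{Vn}
V_n=\frac{R_0^{-n}}{(n+1)!}\int\prod_{i=0}^n\nu(d\gamma_i)[\gamma_i]\;F^{\rm T}(\gamma_0,\dots,\gamma_n)\,.
\end{equation}
Here the chains are open and live in the covering space $\Z\times\R^3$, and $\gamma_0$ starts in a fundamental domain of $\T$. The kernel of $V_n$ is a real measure, invariant under translations and $O(3)$. It does not depend on $\beta$ or $L$, and it depends on $\mu$ only through factors $e^{\pm\mu\tau}$ on the fields. By the proof of Lemma~\ref{mayer} it has an exponential moment, uniformly for $R_0\le1$ and $e^\mu\kappa\le4/5$.

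\begin{lem}\label{rep}
Let $e^\mu\kappa<4/5$, $L\ge\beta$ and $M\ge1$, and let $R_0\ln\beta$ be small. With $Z_0^L$ the free partition function,
\[
Z^L=Z_0^L\;\E_D\exp\Big(\sum_{n=1}^MR_0^nV_n+V_{\rm rem}\Big)\,.
\]
If the fields are replaced by odd elements of norm at most $t\ge1$, with $R_0t^2$ small, then
\begin{equation}\label{rem}
\|V_{\rm rem}\|\le C\beta L^3t^2\big[(CR_0t^2)^{M+1}+e^{-c\beta}\big]\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\mu<0$ and insert (\ref{defF}) in (\ref{gin}). The result converges absolutely, since $\theta+\kappa=1$. The loops that are cut entirely sum up to $\det(1-\theta w)$, where
\[
\det(1-tw)=\prod_p\big(1+t^\beta ze^{-\beta p^2}\big)^2\,.
\]
Every other loop is either uncut, or a cyclic sequence of uncut open chains joined by runs of cut pieces. Summing over a run gives the propagator $D_{\rm cut}=\theta w/(1-\theta w)$. The sum over the ways of joining the open chains is Wick's rule for this covariance. Indeed, Wick's rule gives a factor $-2$ for each cycle, and antiperiodicity a factor $-1$ for each winding. Thus
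\[
Z^L=\det(1-\theta w)\;\E_{D_{\rm cut}}\sum_{n\ge0}\frac1{n!}\int\prod_{i=1}^n\nu(d\gamma_i)[\gamma_i]\;F(\gamma_1\cup\dots\cup\gamma_n)\,.
\]
By (\ref{gram}) and the first bound in Lemma~\ref{tree}, both sides are analytic in $\mu$ for $|e^\mu|\kappa<4/5$, so the identity holds there.

By Lemma~\ref{mayer} the sum is the exponential of the corresponding sum with $F^{\rm T}$ and $n\ge1$. In the term $n=1$ we split $F(\gamma)=\kappa^{|\gamma|}+(F(\gamma)-\kappa^{|\gamma|})$. The first part gives $\ln\det(1-\kappa w)+\bar\psi Q\psi$, with $Q=\kappa w/(1-\kappa w)$. We absorb it by (\ref{shift}), using
\[
\frac1{D_{\rm cut}}-Q=\frac1D\,,\qquad(1-\theta w)(1-\kappa w)(1-QD_{\rm cut})=1-w\,.
\]
This is allowed because $\|\psi(x)\|^2\le C\ln\beta$ for the covariance $D$. It produces the prefactor $\det(1-w)=Z_0^L$.

A connected family of chains with $\sum\zeta(\gamma_i)\le c\beta$ contains no loop and lifts to the covering space, uniquely up to translation and with the same $F^{\rm T}$. A single chain of this size has $F(\gamma)=\kappa^{|\gamma|}$. So $V_{\rm rem}$ consists of families of more than $M+1$ chains and of families with $\sum\zeta(\gamma_i)>c\beta$. Lemma~\ref{mayer} gives (\ref{rem}).
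\end{proof}

\section{Validity of Perturbation Theory}\label{IR}

Let $p_n$ be the coefficient of $\lambda^n$ in $(\beta L^3)^{-1}\ln\E_D\exp(\sum_k\lambda^kV_k)$, in the limit $L\to\infty$. It is a finite sum of connected Feynman graphs on $(\Z/\beta\Z)\times\R^3$. We now use units in which $R_0\ll1\ll\ell$.

\begin{prop}\label{PIR}
For every integer $N\ge3$ there is $q\ge N+5$ with the following property. Let $M=7N$. If $\ell$ is large and
\begin{equation}\label{regime}
z\ge1/8\,,\qquad\beta\in\N\,,\qquad\ell^q\le1/R_0\le\ell^{2q}\,,\qquad\beta\le R_0^{-N}\,,
\end{equation}
then $\big|P-P_0-\sum_{n=1}^Mp_nR_0^n\big|\le CR_0^N$.
\end{prop}

Until Subsect.~\ref{ssend} we assume only that $M$ is fixed, $R_0\le1$, $z\ge1/8$, $\ell$ is large, and
\[
\ell^3\beta\le L\le\ell^A
\]
for some fixed $A$. Then $|\mu|\le3\ell^{-2}$, and either $\mu=\ell^{-2}$ or $\beta=\ell^2$. We write $X\prec X'$ if $X\le C\ell^cX'$ with an exponent $c$ that is {\it independent of $A$}. The constant $C$ may depend on $A$, and both may depend on $M$ and on the degrees of the polynomials involved. For instance, $\ln\beta\prec1$. A quantity is {\it negligible} if it is $O(\ell^{-K})$ for every $K$.

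\subsection{Fixing the Fermi Surface}

The interaction changes the Fermi radius. We compensate for this by working on the torus of side $L/\sigma$, with $|\sigma-1|\le1/10$. The field on this torus can be written as $\sigma^{3/2}(e^{(\sigma^2/2-1/4)\Delta}\psi)(\tau,\sigma\bx)$, where $\psi$ lives on $\T$ and has covariance
\[
\tD_\sigma=\theta e^{-i\omega+\mu-p^2/2}\,\frac{1-\kappa w_\sigma}{1-w_\sigma}\,,\qquad w_\sigma(k)=w(\omega,\sigma p)\,.
\]
Let $V_n^\sigma$ and $V^\sigma_{\rm rem}$ be the interactions in terms of $\psi$. Put $\tD=\tD_1$ and
\begin{equation}\label{Q}
Q_\sigma=\frac1\tD-\frac1{\tD_\sigma}=\frac{e^{p^2/2}\big(e^{-\sigma^2p^2}-e^{-p^2}\big)}{(1-\kappa w_\sigma)(1-\kappa w)}\,,\qquad
U(\sigma,\lambda)=\bar\psi Q_\sigma\psi+\sum_{n=1}^M\lambda^nV_n^\sigma\,.
\end{equation}
Since $\ln\det(1-\kappa w_\sigma)$ is negligible, (\ref{shift}) gives
\begin{equation}\label{dil}
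Z_0^{L/\sigma}\,\E_{\tD_\sigma}F=Z_0^L\,\E_\tD\big[e^{\bar\psi Q_\sigma\psi}F\big]
\end{equation}
up to a factor, independent of $F$, whose logarithm is negligible.

Because of the Gaussian smoothing, the kernels of $U$ are smooth functions of $\sigma$ with values in $L^1$ with any polynomial weight, uniformly in all parameters. (Integrals of kernels are taken with one argument fixed.) We shall choose
\[
\sigma(\lambda)=1+\sum_{n=1}^M\sigma_n\lambda^n\,,\qquad\sigma_n\in\R\,,\quad|\sigma_n|\prec1\,,
\]
and denote by $U_\lambda=\sum_{n=1}^M\lambda^nU_n$ the Taylor polynomial of $U(\sigma(\lambda),\lambda)$. The polynomial $U_n$ has degree at most $2n+2$. It is the sum of $\sigma_n\bar\psi\,\partial_\sigma Q_1\psi$ and of terms that involve only $\sigma_1,\dots,\sigma_{n-1}$.

\subsection{Operator Bounds on a Single Scale}

Let $e(k)=(\sin^2(\omega/2)+(p^2-\mu)^2)^{1/2}$. Then $e(k)\ge1/\beta$ and $|\tD(k)|\le Ce^{-p^2/4}/e(k)$. We use scales $h$ between $h_0=1/(2\beta)$ and $h_1=\ell$. Note that $\int_{h_0}^{h_1}dh/h\prec1$. Let $\chi_h=\chi(e(k)/h)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Thus $\chi_{h_0}=0$. A dot denotes $\partial_h$.

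We include in $x$ the spin and the index that distinguishes $\psi$ from $\bar\psi$. Covariances then become antisymmetric operators on $\Hh=L^2(\T;\C^4)$. Polynomials are described by antisymmetric, translation invariant kernels $W(x_1,\dots,x_m)$ with an even number $m$ of legs. A kernel, or a multiplier, is {\it $h$-local} if
\[
\int|W|\,\big(1+h\,{\rm diam}\{x_i\}/\ell\big)^K\,dx_2\cdots dx_m\le C_K\,\ell^{C}\qquad\text{for all }K\,,
\]
where the exponent may depend on $A$ but not on $K$. Its part of diameter larger than $\ell^2/h$ is then negligible. A {\it line of scale $h$} is an $h$-local multiplier $\Gamma$, supported in $\{e\le2h\}$, with $\|\Gamma\|\prec1/h$. Each momentum derivative of $\chi_h$, or of $\tD$ on the support of $\dot\chi_h$, costs at most a factor $C\ell/h$. Hence $\chi_h$ is $h$-local, and $\dot\chi_h$ and $h\dot\chi_h\tD$ are lines of scale $h$. They remain so when multiplied by $\chi_{h'}$ with $h'\ge h$.

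A {\it field} $Y$ is a function of $x$ with values in the odd elements, of bounded degree, of some finitely generated Grassmann algebra $\Gg$. Let $[Y]$ be the norm of the operator
\[
\Hh\otimes\Gg\ni\Phi\ \longmapsto\ \Big(\int dx\,\big(\partial_\alpha Y(x)\big)\Phi(x)\Big)_\alpha\in\bigoplus_\alpha\Gg\,.
\]
For a bounded operator $\Gamma$ on $\Hh$ and $\phi\in\Hh$ we have
\begin{equation}\label{basic}
[\Gamma Y]\le\|\Gamma\|\,[Y]\,,\qquad\Big\|\int\phi\,Y\Big\|\le C\|\phi\|_2\,[Y]\,,
\end{equation}
the latter by Lemma~\ref{poin}. Inserting fields into all legs of $W$ but one gives a field $W[Y_2,\dots,Y_m]$. Inserting them into all legs but two gives an integral operator $W[Y_3,\dots,Y_m]$ on $\Hh\otimes\Gg$. We make the following definitions.
\begin{itemize}
\item A field is {\it good at scale $h$} if its Fourier support lies in $\{e\le2h\}$ and $[1_\square Y]\prec h^{-1/2}$ for all space-time cubes $\square$ of side $1/h$.
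\item An $h$-local kernel with $m\ge4$ legs is {\it good at scale $h$} if $\|W[Y_3,\dots,Y_m]\|\prec h$ for all fields that are good at scale $h$. The bound may depend on the fields only through their degrees and the constants in their bounds.
\item An $h$-local kernel with two legs is {\it good at scale $h$} if its symbol satisfies $|\widehat W(k)|\prec h$ for $e(k)\le2h$.
\end{itemize}
All bounds below are uniform in the scales.

\begin{lem}\label{good}
Let $h_0\le h'\le h\le h_1$.

{\rm(a)} If $Y$ is good at scale $h'$, then $(h/h')^{1/2}Y$ is good at scale $h$, and $\|Y(x)\|\prec1$.

{\rm(b)} A kernel with $m\ge4$ that is good at scale $h$ is good at scale $h'$. An $h_1$-local kernel with $L^1$ norm $\prec1$ is good at scale $h_1$.

{\rm(c)} Let $W$, $W'$ and the $Y_i$ be good at scale $h$, and let $\Gamma$ be a line of scale $h$. Then the field $\Gamma W[Y_2,\dots,Y_m]$ is good at scale $h$. So are the antisymmetrized kernels obtained by joining $W$ and $W'$ with $\Gamma$ and, if $m\ge4$, by contracting two legs of $W$ with $\Gamma$. If the resulting kernel has two legs, its symbol is $\prec h$ for all $k$.
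\end{lem}

\begin{proof}
(a) Let $\square$ have side $1/h$. We first show that
\begin{equation}\label{trace}
\|1_\square\,\chi_{2h'}\|\prec h'/h\,.
\end{equation}
This is trivial if $h'\ge\ell^{-2}/8$. Otherwise $\mu=\ell^{-2}$, and we may assume $h\le1$. Choose a function $\phi\ge1_\square$ whose Fourier transform is supported in $|k|\le h$ and bounded by $Ch^{-4}$. By Schur's test in momentum space,
\[
\|\chi_{2h'}\phi\,\chi_{2h'}\|\le\frac{Ch^{-4}}{\beta L^3}\,\sup_k\#\{k':|k'-k|\le h,\ e(k')\le4h'\}\,.
\]
There are at most $C\beta h'$ frequencies in this set. The spatial momenta lie in the intersection of a ball of radius $h$ with a shell of width $C\ell h'$, and there are at most $CL^3\ell h'h^2$ of them. This proves (\ref{trace}).

Now write $1_\square Y=\sum_{\square'}(1_\square\chi_{2h'}1_{\square'})1_{\square'}Y$, with cubes $\square'$ of side $1/h'$. The number of cubes within distance $\ell^2/h'$ of $\square$ is $\prec1$, and the others contribute negligibly. Hence $[1_\square Y]\prec(h'/h)h'^{-1/2}$, as claimed. In particular $Y$ is good at scale $h_1$. The pointwise bound follows by writing $Y=\chi_{2h_1}Y$, decomposing into cubes and using (\ref{basic}).

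(b) By (a), fields that are good at scale $h'$ give
\[
\|W[Y_3,\dots,Y_m]\|\prec(h'/h)^{(m-2)/2}\,h\le h'\,.
\]
The second claim follows from Schur's test and the pointwise bound.

(c) Locality is preserved by joining and contracting, so we only need to bound norms. Let $Y=\Gamma W[Y_2,\dots,Y_m]$. By the Leibniz rule, the operator that defines $[1_\square Y]$ is a sum over $i$. Up to a sign, the $i$-th term is the operator that defines $[Y_i]$, composed with $W_i\Gamma^{\rm t}1_\square$. Here $W_i$ is the operator obtained by omitting $Y_i$, and $\|W_i\Gamma^{\rm t}\|\prec1$, also when $m=2$. By locality and the pointwise bound, the part of $W_i\Gamma^{\rm t}1_\square$ that maps to distances larger than $2\ell^2/h$ from $\square$ is negligible. The remaining region is covered by $\prec1$ cubes. Hence $[1_\square Y]\prec h^{-1/2}$.

Next join $W$ and $W'$, and insert good fields into all legs but two. If one free leg belongs to each factor, we get $W[\cdots]\,\Gamma\,W'[\cdots]$, which has norm $\prec h\cdot h^{-1}\cdot h$. If both belong to $W$, say, we get $W[Y,\dots]$ with the good field $Y=\Gamma W'[\cdots]$, which also has norm $\prec h$.

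For the contraction, take a singular value decomposition $\Gamma(x,y)=\sum_id_i\phi_i(x)\phi_i'(y)$. With new generators $\xi_i,\bar\xi_i$, the fields $Y=\|\Gamma\|^{1/2}\sum\phi_i\xi_i$ and $Y'=\|\Gamma\|^{1/2}\sum\phi_i'\bar\xi_i$ are good at scale $h$. So $\|W[Y,Y',Y_5,\dots,Y_m]\|\prec h$. Take the partial expectation of this operator in the vector (\ref{pair}), with $\sin2t_i=d_i/\|\Gamma\|$. This does not increase the norm, and yields one half of the operator of the contracted kernel.

If the result has two legs, these arguments bound its norm on all of $\Hh$.
\end{proof}

\subsection{The Flow Equation}

In this subsection and the next, $\psi$ contains only the finitely many modes with $e(k)\le2h_1$, and $\E=\E_\tD$. We work with power series in $\lambda$ modulo $\lambda^{M+1}$. Define the effective interaction by
\[
e^{\Ww_h(\psi)}=\E_{(\chi_{h_1}^2-\chi_h^2)\tD}\;e^{U_\lambda(\psi+\,\cdot\,)}\,.
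\]
Let $W_h^{n,m}$ be its kernel of order $\lambda^n$ with $m\le2n+2$ legs. Differentiation gives Polchinski's equation,
\begin{equation}\label{flow}
W_h^{n,m}=W_{h_1}^{n,m}+\int_h^{h_1}\Sigma_{h'}^{n,m}\,\frac{dh'}{h'}\,.
\end{equation}
Here $W^{n,m}_{h_1}$ is a kernel of $U_n$. The source $\Sigma_h^{n,m}$ is a fixed linear combination of the contraction of $W_h^{n,m+2}$ and of the joinings of $W_h^{n',m'}$ with $W_h^{n-n',m+2-m'}$, $0<n'<n$. The line used in them is $2h\chi_h\dot\chi_h\tD$.

\begin{lem}\label{renorm}
One can choose real $\sigma_n$, with $|\sigma_n|\prec1$, such that $W_h^{n,m}$ is good at scale $h$ for all $h$, all $n\le M$ and all $m\ge2$.
\end{lem}

\begin{proof}
We use induction, upwards in $n$ and downwards in $m$. By Lemma~\ref{good}(c), $\Sigma_h^{n,m}$ is good at scale $h$. For $m\ge4$ the claim follows from (\ref{flow}) and Lemma~\ref{good}(b). These kernels do not involve $\sigma_n$, and neither does $\Sigma_h=\Sigma_h^{n,2}$.

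It remains to treat $W_h=W_h^{n,2}$. By the $U(2)$ symmetry, $\Sigma_h$ has a scalar symbol, and $|\widehat\Sigma_h(k)|\prec h$ for all $k$. If $\beta=\ell^2$, then $1\prec h$ for all scales and we take $\sigma_n=0$. So let $\mu=\ell^{-2}$.

Consider the same graphs on $(\Z/\beta\Z)\times\R^3$. Their periodization differs from the graphs on $\T$ by terms in which a cycle winds around the spatial torus. Such a term contains a line or a vertex of diameter at least $cL\ge c\ell^3/2h$, and is negligible. We may therefore replace $\widehat\Sigma_h$ and $\widehat W_h$ by their infinite volume versions. These are defined for all $p\in\R^3$, are radial in $p$, and turn into their complex conjugates under $\omega\mapsto-\omega$. We claim that
\begin{equation}\label{bern}
|\widehat\Sigma_h(k)|\prec h\,,\qquad|\widehat\Sigma_h(k)-\widehat\Sigma_h(k')|\prec|k-k'|+1/\beta\,.
\end{equation}

To see this, restrict the kernel to $|x|\le\ell^2/h$, which causes a negligible error. By Bernstein's inequality its symbol $\phi$ then satisfies $\|\nabla_p\phi\|_\infty\le C\ell^2h^{-1}\|\phi\|_\infty$. As $\ell^2/h\ll L$, it follows that $\|\phi\|_\infty$ is at most twice the supremum over the momentum lattice. This gives (\ref{bern}) at fixed $\omega$. If $h\ge\ell^3/\beta$, then $\ell^2/h\ll\beta$, and the same argument applies to $\omega$. If $h<\ell^3/\beta$, the second bound follows from the first.

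Let $\Ll W$ be the mean of the two values of $\widehat W$ at $p^2=\mu$, $\omega=\pm\pi/\beta$. It is real. By (\ref{Q}),
\[
\Ll\,\partial_\sigma Q_1=-2\mu e^{-\mu/2}\,{\rm Re}\,\big(1-\kappa e^{-i\pi/\beta}\big)^{-2}\,,
\]
which has modulus at least $\ell^{-2}$. So there is a real $\sigma_n$, with $|\sigma_n|\prec1$, for which $\Ll W_{h_0}=0$. Then
\[
|\Ll W_h|\le\int_{h_0}^h|\Ll\Sigma_{h'}|\,\frac{dh'}{h'}\prec h\,.
\]
A point $k$ with $e(k)\le2h$ is at distance $\prec h$ from points used in $\Ll$. Thus (\ref{flow}) and (\ref{bern}) give $|\widehat W_h(k)-\Ll W_h|\prec h$, which completes the proof.
\end{proof}

\subsection{A Change of Variables}

We use coordinates $\psi_i$ in a real orthonormal basis of the finite-dimensional space of modes. Then $\tD$ is an invertible antisymmetric matrix, and the $\chi_h$ are symmetric matrices commuting with it. Here $\partial$ is the gradient with respect to $\psi$. Define, order by order in $\lambda$,
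\begin{equation}\label{transport}
\Psi_h=\psi+\tD\,\Xi_h\,,\qquad\Xi_h=\int_{h_0}^h\dot\chi_{h'}(\partial\Ww_{h'})(\chi_{h'}\Psi_{h'})\,dh'\,.
\end{equation}
Let $\Psi$ and $\Xi$ be the values at $h_1$, regarded as polynomials of degree $M$ in $\lambda$. With ${\sf J}_{ij}=\partial_i\Psi_j$ put
\[
\Phi(\lambda)=U_\lambda(\chi_{h_1}\Psi)-\psi\cdot\Xi-\tfrac12(\tD\,\Xi)\cdot\Xi-\Tr\ln{\sf J}\,.
\]
The entries of ${\sf J}$ are even, and we regard it as an operator on $\Hh\otimes\Gg$, restricted to our modes. The Gaussian weight is $\exp(-\frac12\psi\cdot\tD^{-1}\psi)$. If $\|{\sf J}-1\|<1$, Berezin's formula $\int F\,d\psi=\int F(\Psi)\det{\sf J}^{-1}d\psi$ \cite{Be} therefore gives
\begin{equation}\label{ber}
\E\big[F(\psi)\,e^{U_\lambda(\chi_{h_1}\psi)}\big]=\E\big[F(\Psi)\,e^{\Phi(\lambda)}\big]\,.
\end{equation}

\begin{lem}\label{triv}
Let $\Phi_n$ be the Taylor coefficients of $\ln\E\,e^{U_\lambda(\chi_{h_1}\psi)}$. There is $c$, independent of $A$, such that for $|\lambda|\le\ell^{-c}$ we have $\|{\sf J}-1\|\le1/2$, $\|(\chi_{h_1}\Psi)(x)\|\prec1$ and
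\[
\Big\|\Phi(\lambda)-\sum_{n=1}^M\Phi_n\lambda^n\Big\|\prec\beta L^3|\lambda|^{M+1}\,.
\]
Moreover, $|\Phi_n|\prec\beta L^3$ for $n\le M$.
\end{lem}

\begin{proof}
{\it Step 1: the Taylor coefficients of $\Phi$.} Let $E_h=e^{\Ww_h(\chi_h\psi)}$ and $Y=\dot\chi_h(\partial\Ww_h)(\chi_h\psi)$. The heat equation for $e^{\Ww_h}$ gives
\[
\dot E_h=\sum_i\Big(\psi_i-\sum_j\tD_{ij}\partial_j\Big)(Y_iE_h)\,.
\]
Integrating by parts with $\E[\psi_iF]=\sum_j\tD_{ij}\E[\partial_jF]$, we find
\[
\partial_h\E[E_hF]=\E\big[E_h\,(\tD Y)\cdot\partial F\big]\,.
\]
By (\ref{transport}), the functional $F\mapsto\E[F(\Psi_h)]$ satisfies the same linear differential equation. At $h_0$ we have $\Psi_{h_0}=\psi$, and $E_{h_0}$ is the constant ${\cal Z}=\E\,e^{U_\lambda(\chi_{h_1}\psi)}$. Hence $\E[E_{h_1}F]={\cal Z}\,\E[F(\Psi)]$ modulo $\lambda^{M+1}$. By (\ref{ber}), $\E[F(\Psi)(e^\Phi-{\cal Z})]=0$ to this order, for all $F$. The pairing $\E[FF']$ is non-degenerate, so $\Phi=\ln{\cal Z}$ modulo $\lambda^{M+1}$.

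{\it Step 2: bounds.} We show by induction on the order that the coefficients of $\chi_h\Psi_h$ are good at scale $h$. At order zero, $\chi_h\psi=\int_{h_0}^hh'\dot\chi_{h'}\psi\,dh'/h'$. Since $[h'\dot\chi_{h'}\psi]\le Ch'^{-1/2}$, the integrand is good at scale $h'$, and Lemma~\ref{good}(a) applies. At higher orders, (\ref{transport}) gives a similar integral with the line $h'\chi_h\dot\chi_{h'}\tD$. Its integrand is good at scale $h'$ by Lemmas~\ref{good}(c) and~\ref{renorm}. In the same way, the coefficients of $\Xi(x)$ and $(\tD\,\Xi)(x)$ have norm $\prec1$.

The Jacobian of $\Psi_h$ satisfies
\[
h\dot{\sf J}_h={\sf J}_h\,\chi_h\,(\partial^2\Ww_h)(\chi_h\Psi_h)\,(h\dot\chi_h\tD)^{\rm t}\,,\qquad{\sf J}_{h_0}=1\,.
\]
The coefficients of the factor multiplying ${\sf J}_h$ have norm $\prec h\cdot h^{-1}$, and the one of order zero vanishes. So the coefficients of ${\sf J}$ have norm $\prec1$.

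For suitable $c$ it follows that $\|{\sf J}-1\|\le1/2$ and $\|\Phi(\lambda)\|\prec\beta L^3$ for complex $|\lambda|\le2\ell^{-c}$. For the trace we use that the number of modes is $\prec\beta L^3$. Cauchy's estimate and Step 1 now give the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{PIR}}\label{ssend}

Take $L=R_0^{-2N}$, $\lambda=R_0$ and $\sigma=\sigma(\lambda)$. Our assumptions hold with $A=4qN$, and $\beta L^3\lambda^{M+1}\le R_0$. The finitely many exponents hidden in the symbol $\prec$ do not depend on $A$. We can therefore choose $q$ larger than all of them.

By Lemma~\ref{rep} and (\ref{dil}), up to a negligible error in the logarithm,
\[
Z^{L/\sigma}=Z_0^L\;\E_\tD\exp\big(U(\sigma,\lambda)+V^\sigma_{\rm rem}\big)\,.
\]
Write the field as $\chi_{h_1}\psi+\psi'$, where $\psi'$ is independent of $\psi$ and has covariance $(1-\chi_{h_1}^2)\tD$. By (\ref{gram}), $\|\psi'(x)\|\le Ce^{-c\ell}$. Applying (\ref{ber}) to $\psi$, we see that the expectation equals $\exp(\sum_{n\le M}\Phi_n\lambda^n)\,\E\,e^{\cal R}$, where
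\[
{\cal R}=\Phi(\lambda)-\sum_{n=1}^M\Phi_n\lambda^n+\big(U(\sigma,\lambda)+V_{\rm rem}^\sigma\big)(\chi_{h_1}\Psi+\psi')-U_\lambda(\chi_{h_1}\Psi)\,.
\]
Lemma~\ref{triv}, (\ref{rem}) and Taylor's theorem give $\|{\cal R}\|\prec\beta L^3\lambda^{M+1}$, up to negligible terms. Hence $\|{\cal R}\|\le1/2$, and $|\ln\E\,e^{\cal R}|\le C$ by (\ref{gram}). We conclude that
\begin{equation}\label{lnZ}
\ln Z^{L/\sigma}=\ln Z_0^L+\sum_{n=1}^M\Phi_n\lambda^n+O(1)\,.
\end{equation}

It remains to identify the $\Phi_n$. Restoring $\psi'$ changes them negligibly. Treat $\sigma$ and $\lambda$ as independent variables. By (\ref{dil}), the coefficient of $\lambda^n$ in $(\beta L^3)^{-1}\ln(Z_0^L\,\E_\tD e^{U(\sigma,\lambda)})$ is $\sigma^{-3}$ times the analogue of $p_n$ for the torus of side $L/\sigma$, up to a negligible error; here $p_0=P_0$. Since $L\ge\ell^3\beta$, winding terms are negligible, so this coefficient differs negligibly from $\sigma^{-3}p_n$. Each $\sigma$-derivative of the difference is bounded by a power of $\ell$. By interpolation, these derivatives are negligible as well. Thus, modulo $\lambda^{M+1}$ and up to negligible errors in the coefficients,
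\[
\frac{\sigma(\lambda)^3}{\beta L^3}\Big(\ln Z_0^L+\sum_{n=1}^M\Phi_n\lambda^n\Big)=\sum_{n=0}^Mp_n\lambda^n\,.
\]
All coefficients of the polynomial on the left are $\prec1$. So (\ref{lnZ}) yields $P^{L/\sigma}=\sum_{n=0}^Mp_nR_0^n+O(R_0^N)$. By Lemma~\ref{size}, $|P^{L/\sigma}-P|\le CL^{-1/2}=CR_0^N$. \qed

\section{Expansion of the Feynman Graphs}\label{UV}

We now keep $v$ and $z$ fixed and let $\ell$ grow, with $\beta\in\N$. The ratio $\beta/\ell^2=\max\{1,\ln z\}$ is then fixed, and crude bounds in this ratio will suffice.

\begin{prop}\label{PUV}
Let $R_0\le1$ and $1/8\le z<\infty$. For $n\le M$, every $J$ and large $\ell$,
\begin{equation}\label{pn}
\ell^5p_n=\sum_{j=1}^J\ell^{-j}\Pp_{nj}(\ln\ell)+O\big((\beta/\ell^2)^{c_n}\ell^{-J}\big)\,.
\end{equation}
The $\Pp_{nj}$ are polynomials whose coefficients depend only on $v$ and $z$. Their degrees and the error are uniform in $R_0$ and $z$, and $c_n$ does not depend on $J$. Modulo $\lambda^{M+1}$, the sums $\Pp_j=\sum_n\lambda^n\Pp_{nj}$ satisfy
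\begin{equation}\label{low}
\Pp_1=\tfrac14g\hat\rho^2\,,\qquad\Pp_2=\frac{g^2}{64\pi^2}\,\ell^7P_2\,,\qquad\Pp_3=g^3F_3(z)+\alpha(\ln\ell)\,\hat\rho\hat P\,.
\end{equation}
Here $F_3$ is independent of $v$, while $g$ and $\alpha$ are series in $\lambda$ that are independent of $z$. The coefficients of $g$ are numbers, bounded uniformly in $R_0$.
\end{prop}

The proof takes up the rest of this section.

\subsection{Separation of Short Times}

Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,1/2]$, $\vartheta(1)=1/\theta$ and $\vartheta=1$ on $[2,\infty)$. For $2u^2\le\beta$ define
\[
D^u(\tau,p)=\Big(\vartheta(\tau/u^2)-\frac1{1+z^{-1}e^{\beta p^2}}\Big)e^{-\tau(p^2-\mu)}\,,\qquad0\le\tau\le\beta\,.
\]
Its antiperiodic extension is smooth in $\tau\in\R$. By (\ref{defD}), $D=\theta^2D^1$ at integer times, and we absorb the factors $\theta$ in the $V_n$. The difference $D^1-D^u$ is the antiperiodization of $e^{\mu\tau}(\Theta_1-\Theta_u)$, where
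\[
\Theta_u(x)=\vartheta(\tau/u^2)(4\pi\tau)^{-3/2}e^{-\bx^2/4\tau}\,.
\]

We take $u=\delta\ell$, where $\delta>0$ is small, depending on $M$ and $J$, and integrate over $D^1-D^u$ first. These lines have duration at most $2u^2$. A cycle formed by them can wind around the time circle only if one of its vertices has duration at least $\ell$. Such terms are $O(\beta^{c_n}e^{-c\ell})$. So we may do this integration on $\Z\times\R^3$. There the factors $e^{\pm\mu\tau}$ can be moved to the external legs, and we are left with the effective interaction for $\mu=0$ and covariance $\Theta_1-\Theta_u$. It does not depend on $z$.

This interaction has no terms with fewer than four legs. Indeed, both the chains in (\ref{Vn}) and the lines run forward in time. They cannot form closed cycles, and in a graph with two legs they form a single path. No two chains then share a time interval, so $F^{\rm T}=0$.

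\subsection{The Flow in the Vacuum}

For any $u\ge1$ put $s=1/u$. Measure lengths in units of $u$ and times in units of $u^2$, and multiply the fields by $u^{3/2}$. We write the term of order $\lambda^n$ with $m\ge4$ legs as
\[
\int_sdx\,\big\langle X^{n,m}(s),\psi(x+\cdot)^{\otimes m}\big\rangle\,,\qquad\int_sdx=s^2\sum_{\tau\in s^2\Z}\int d\bx\,,
\]
with an antisymmetric distribution $X^{n,m}(s)$ on $(\R^4)^m$. For $s=1$ it is read off from (\ref{Vn}), with $x$ the starting point of $\gamma_0$. Let $\Dd_t$ be the push-forward under $(\tau,\bx)\mapsto(t^2\tau,t\bx)$, and $d=3m/2-5\ge1$. Polchinski's equation is solved by
\begin{equation}\label{vac}
X^{n,m}(s)=s^d\Dd_sX^{n,m}(1)+\int_s^1t^d\,\Dd_t\,\Sigma^{n,m}(s/t)\,\frac{dt}t\,.
\end{equation}
As in (\ref{flow}), $\Sigma^{n,m}(s)$ consists of the contraction of $X^{n,m+2}(s)$ and of joinings of terms of lower order. The line is now the fixed function $\Gamma=-\partial_u\Theta_u|_{u=1}$. It is smooth, has compact support in $\tau$ and Gaussian decay in $\bx$. Before antisymmetrization, the joining of $X$ and $X'$ acts on a test function $\phi$ as
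\begin{equation}\label{join}
\int_sdx\,\big\langle X\otimes X',\ \Gamma(y_1-y_1'-x)\,\phi(y_2,y_3,\dots,x+y_2',x+y_3',\dots)\big\rangle\,.
\end{equation}

Let $\Ee_K$ be the space of functionals that are bounded on the set of $\phi$ with $|\partial^\alpha\phi(y)|\le e^{|y|/K}$ for $|\alpha|\le K$. These spaces increase with $K$, and $X^{n,m}(1)$ is bounded in one of them, uniformly in $R_0$. Given $K$ and $J$, the following statements hold for maps from $\Ee_K$ to $\Ee_{K'}$ with $K'$ large enough.
\begin{itemize}
\item Contraction and joining are bounded. By Poisson summation, replacing the sum over $\tau$ in (\ref{join}) by an integral causes an error $O(s^{J+1})$.
\item By Taylor's theorem, $t^d\Dd_t=\sum_{d+i\le J}t^{d+i}\Dd^{(i)}+O(t^{J+1})$ for $t\le1$. The range of $\Dd^{(i)}$ consists of derivatives of order $i$ of the delta function at the origin, where a time derivative counts twice.
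\end{itemize}

We claim that for every $J$, in a suitable $\Ee_K$,
\begin{equation}\label{phg}
X^{n,m}(s)=\sum_{j=1}^Js^jX_j^{n,m}(\ln s)+O(s^{J+1/2})\,,
\end{equation}
with polynomials $X_j^{n,m}$. By induction, upwards in $n$ and downwards in $m$, the source has such an expansion. Insert it in (\ref{vac}), together with the expansion of $t^d\Dd_t$. A product of two explicit terms is integrated explicitly. In the product of $t^{d+i}\Dd^{(i)}$ with the remainder of the source, we extend the integral to $t\in(s,\infty)$ and get a constant times $s^{d+i}$. In the product of the remainder of $t^d\Dd_t$ with an explicit term of the source, we extend it to $t\in(0,1)$ and get $s^j$ times a polynomial in $\ln s$. The errors made in this way, and the product of the two remainders, are $O(s^{J+1/2})$. This proves (\ref{phg}).

Now let $u=\delta\ell$. Up to the winding terms, $u^5p_n$ is a finite sum of connected graphs with vertices $X^{n',m}(s)$ and with the rescaled lines $D^u$. These lines depend only on $z$ and $\delta$. Each of their derivatives is bounded by $C(\beta/\ell^2)^4(1+|\bx|)^{-4}$, since a derivative in $p$ costs a factor $C\beta/\ell^2$. The legs carry factors $e^{\pm\mu u^2\tau}$ with $|\mu u^2|\le3\delta^2$, which are admissible in $\Ee_K$ if $\delta$ is small.

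Integrating along a spanning tree, we see that each graph is a multilinear form on $\Ee_K$ of norm at most $C(\beta/\ell^2)^{c_n}$, with $c_n$ independent of $K$. The sums over times are Riemann sums of smooth periodic functions, and can be replaced by integrals with an error of this size times $s^J$. The forms then no longer depend on $s$, and (\ref{pn}) follows from (\ref{phg}).

\subsection{The First Three Coefficients}

Let $X^m=\sum_n\lambda^nX^{n,m}$. By a {\it contact term} we mean $s^{d+i}$ times a polynomial in $\ln s$ with values in the range of $\Dd^{(i)}$. The computation above shows that a term $s^j\Sigma_j$ of the source without logarithms produces $s^j$ times a fixed linear function of $\Sigma_j$, plus contact terms. The initial value in (\ref{vac}) produces only contact terms, and so do, at order $s^j$, all terms of the source of other orders. A contact term can contain a logarithm only if the source has a term of the same order.

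Since $d\ge m/2-1$, induction shows that the expansion of $X^m$ has no terms of order less than $m/2-1$. In particular the source of $X^4$ starts at order $s^2$. Up to order $s^3$, contact terms occur only for $m=4$ and $i\le2$. The one with $i=0$ is $sg\,\bar\psi_\uparrow\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow$, without logarithms, and this defines $g$. The one with $i=1$ vanishes, because all distributions are even in $\bx$.

Going through $m=6,4$ at order $s^2$, and then through $m=8,6,4$ at order $s^3$, we find the following. For $j\le3$ the coefficient of $s^j$ in $X^m$ is $g^j$ times a distribution that does not depend on $v$, apart from a contact term with $m=4$ and $i=2$.

At order $s^3$ this contact term enters only through graphs with one vertex and two lines. For $x$ near $0$,
\[
e^{-\mu\tau}D^u(x)=-\int\frac{dp}{(2\pi)^3}\,\frac{e^{ip\bx-\tau p^2}}{1+z^{-1}e^{\beta p^2}}\,.
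\]
At the origin this function equals $-\rho_0/2$, and its spatial gradient vanishes. Its time derivative and its second spatial derivatives are constant multiples of the kinetic energy density $\frac32P_0$. This proves the formulas for $\Pp_1$ and $\Pp_3$, and shows that $\Pp_2=g^2F_2(z)$ with $F_2$ independent of the interaction.

To compute $F_2$ we may take $V_1=\int dx\,\bar\psi_\uparrow\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow$ and $V_n=0$ for $n\ge2$, with covariance $D^1$. All of the above applies to this model, and $g=\lambda+O(\lambda^2)$. Hence $\ell^{-7}F_2$ is the term of order $\ell^{-7}$ in
\[
p_2=\frac12\int dx\,\Big(E(x)^2+\frac12\rho_0^2E(x)\Big)\,,\qquad E(\tau,\bx)=D^1(\tau,\bx)D^1(\beta-\tau,\bx)\,.
\]
For $2\le\tau\le\beta-2$ we have $E=G(\tau,\bx)G(\beta-\tau,\bx)$. It follows that $\int dx\,E=\frac12\partial_\mu\rho_0+O(\ell^{-3})$, and that for $1\le\tau\le\beta/2$
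\[
\int d\bx\,E^2=\tfrac14\rho_0^2\,\vartheta(\tau)^2(8\pi\tau)^{-3/2}+O(\ell^{-8}\tau^{-1/2})\,.
\]
The term $\tau=0$ is $O(\ell^{-9})$. We sum the singular part explicitly and treat the rest as a Riemann sum. Then $\int dx\,E^2$ is a constant times $\rho_0^2$, which has order $\ell^{-6}$, plus the limit in (\ref{P2}), plus $o(\ell^{-7})$. Thus $64\pi^2F_2=\ell^7P_2$, and Proposition~\ref{PUV} is proved. \qed

\section{Putting Things Together}\label{together}

The unit of length in the last two sections was arbitrary, within limits, and $f$ does not depend on it. We use this freedom to derive difference equations for $f$. Let $(S_rf)(\eps)=f(\eps/r)$ and
\[
\Lambda_r=\prod_{j=1}^J(S_r-r^{-j})^K\,.
\]

\begin{lem}\label{diff}
Let $f$ be a continuous function on $(0,\eps_0]$ with values in a Banach space. If $\Lambda_rf=O(\eps^{N+1/2})$ for $r=2$ and $r=3$, then $f=\sum_{j=1}^N\eps^jf_j(\ln\eps)+O(\eps^{N+1/2})$ with polynomials $f_j$.
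\end{lem}

\begin{proof}
If $\phi=O(\eps^{N+1/2})$ is continuous, the equation $(S_r-r^{-j})\phi'=\phi$ has a continuous solution with the same bound. For $j\le N$ take $\phi'=-\sum_{i\ge0}r^{j(i+1)}S_r^i\phi$. For $j>N$ extend $\phi$ continuously so that it vanishes for large $\eps$, and take $\phi'=\sum_{i\ge1}r^{-j(i-1)}S_r^{-i}\phi$.

So, up to $O(\eps^{N+1/2})$, $f$ is a continuous solution of $\Lambda_rf=0$. Such a solution is a finite sum of terms $\eps^j(\ln\eps)^k\phi^{(r)}_{jk}(\ln\eps)$, where $\phi^{(r)}_{jk}$ is continuous and has period $\ln r$. Compare the two representations term by term, in order of decreasing size, for $j\le N$. Each difference $\phi_{jk}^{(2)}-\phi_{jk}^{(3)}$ is almost periodic and tends to zero, so it vanishes. A continuous function with periods $\ln2$ and $\ln3$ is constant.
\end{proof}

\subsection{Existence of the Expansion}

Fix $N\ge3$, and take $q$ and $M$ from Proposition~\ref{PIR}. Since $c_n$ does not depend on $J$, we can choose $J$ so large that the error in (\ref{pn}) is $O(R_0^N)$ under the conditions (\ref{regime}). The two propositions then give, with $\lambda=R_0$,
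\begin{equation}\label{both}
f(a/\ell,z)=\sum_{j=1}^J\ell^{-j}\Pp_j(\ln\ell)+O(\ell^5R_0^N)\,.
\end{equation}

Let $\eps$ be small, $z\ge1/8$ and $\ln z\le\eps^{2-N}$. Choose the unit of length so that $\beta\in\N$ and $\ell$ is within a factor $2$ of $\eps^{-2/(3q+2)}$. Then $R_0$ is comparable to $\ell^{-3q/2}$, the conditions (\ref{regime}) hold, and the error in (\ref{both}) is $O(\eps^{N-1})$. All this remains true if we multiply $\ell$ by a bounded integer, keeping $v$ and $z$ fixed. This does not change the polynomials $\Pp_j$. For large $K$ the operator $\Lambda_r$ annihilates the sum in (\ref{both}). Hence
\begin{equation}\label{ann}
|\Lambda_rf(\eps,z)|\le C\eps^{N-2}\,,\qquad r=2,3\,.
\end{equation}
By (\ref{lipT}) this extends to all $z\in[1/8,\infty]$.

For small $z$ we use the analyticity established after (\ref{fug}). By the two-constants theorem, an analytic function that is bounded by $1$ in $|z|<1/2$ and by $t\le1$ on $[1/8,1/4]$ is bounded by $t^c$ in $|z|\le1/4$, with an absolute constant $c>0$. So (\ref{ann}) holds in this disc with the exponent $c(N-2)$.

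Let ${\cal X}$ be the Banach space of continuous functions on $\{|z|\le1/4\}\cup[1/4,\infty]$ that are analytic in the disc and have a double zero at the origin. The map $\eps\mapsto f(\eps,\cdot)\in{\cal X}$ is continuous; on the disc this follows again from the two-constants theorem. Since $N$ is arbitrary, Lemma~\ref{diff} gives an asymptotic expansion
\begin{equation}\label{inX}
f(\eps,\cdot)\sim\sum_{j\ge1}\eps^jf_j(\ln\eps)\qquad\text{in }{\cal X}\,.
\end{equation}
The function $\hat\rho^2$ is continuous and positive on $(0,\infty]$ and has a double zero at $0$. By the Schwarz lemma, division by $\hat\rho^2$ is a bounded map from ${\cal X}$ to $C([0,\infty])$. As $\ell^5a\rho_0^2=\eps\hat\rho^2$, this proves (\ref{main}).

\subsection{Identification of the First Terms}

By continuity and analyticity, it suffices to identify $f_1$, $f_2$ and $f_3$ for fixed $z\ge1/8$ with $\beta/\ell^2$ rational. For two such values of $z$ we can use the same $\ell$ and the same $v$ in (\ref{both}). Take $N=10$, and compare (\ref{both}) with (\ref{inX}) at the points $2^i\ell$, for a bounded number of $i$. The sequences $i\mapsto2^{-ij}i^k$ are linearly independent, so
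\[
\eps^jf_j(\ln\eps)=\ell^{-j}\Pp_j(\ln\ell)+O(\eps^4)\,,\qquad j=1,2,3\,.
\]

By (\ref{old}), $f_1=-2\pi\hat\rho^2$. Then (\ref{low}) shows that the series $g$, truncated at order $M$ and evaluated at $\lambda=R_0$, satisfies $g/\ell=-8\pi\eps+O(\eps^4)$. Inserting this for $j=2$ and letting $\eps\to0$ gives $f_2=\ell^7P_2$. For $j=3$ we obtain
\[
f_3(\ln\eps)+(8\pi)^3F_3=\alpha_\eps\,\hat\rho\hat P+O(\eps)\,,
\]
with $\alpha_\eps$ independent of $z$. Comparing two values of $z$, we see that the coefficients of the logarithms in $f_3$ are constant multiples of $\hat\rho\hat P$. So is the difference of the constant terms of $f_3$ for two potentials.

These multiples are determined by the coefficient of $z^2$, to which order $f=-\ell^5B\rho_0^2$ and $\hat\rho\hat P=\hat\rho^2$. By (\ref{BU}), $f_3$ contains no logarithms, and $f_3+\frac{3\pi}4a^{-3}(a^2r_{\rm e}+6a_p^3)\hat\rho\hat P$ does not depend on $v$. Calling this function $\ell^8P_3$, we arrive at (\ref{third}). Theorem~\ref{T1} is proved. \qed

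\section{Proof of Theorem~\ref{T2} and Corollary~\ref{C1}}\label{last}

We begin with Theorem~\ref{T2}. Suppose first that $\eps\le\eps_0$, so that $B=2\pi a(1+O(\eps^2))$. If $z\ge1/4$, then $\eps\le Ca\rho_0^{1/3}$ and (\ref{allT}) follows from Theorem~\ref{T1}. On the disc $|z|\le1/4$, the function $\ell^5(P-P_0+B\rho_0^2)$ is $O(\eps^2)$ by (\ref{inX}), and it has a triple zero at the origin. It is therefore $O(\eps^2|z|^3)$. This implies (\ref{allT}), since $\eps z\le Ca\rho_0^{1/3}$.

Now let $\eps>\eps_0$. Then $\hat\rho=a^3\rho_0/\eps^3$ is small, and so is $z$. In units with $\beta=2$ we have $R_0\ge c$, and $z\eta$ is comparable to $a^3\rho_0$. Hence (\ref{fug}) converges, and it suffices to show that
\begin{equation}\label{hot}
|P-P_0+B\rho_0^2|\le CBz^3\eta\,.
\end{equation}

For two loops that wind once, let $X=\int dx\,\varphi(\gamma,\gamma'+x)$, and let $\langle\,\cdot\,\rangle$ denote the mean over the two bridges. By the Feynman--Kac formula and the positivity of $\Tr_\pm$, $B$ is comparable to $\langle X\rangle$. As $v\ge c/R_0^2$ on a set of volume at least $cR_0^3$, we have $X\ge cR_0$, and therefore $B\ge c$. Moreover, $\zeta(\gamma)\le4$ unless a piece of $\gamma$ moves by $R_0$, which has probability at most $Ce^{-cR_0^2}$. With (\ref{saus}) and the Schwarz inequality we get, for small $c$,
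\begin{equation}\label{Bw}
\big\langle Xe^{c\zeta(\gamma)+c\zeta(\gamma')}\big\rangle\le C\langle X\rangle+C\eta e^{-cR_0^2}\le CB\,.
\end{equation}

Consider the terms of (\ref{fug}), per unit volume, that are of order $z^3$ or higher. Those with one loop sum to $O(z^3)$. Those with $n\ge2$ loops, one of which winds more than once, are bounded by $(Cz)^{n+1}\eta^{n-1}$. For $n\ge3$ loops that wind once, we repeat the proof of Lemma~\ref{mayer}, using (\ref{Bw}) in place of (\ref{saus}) on one edge of each tree. This gives the bound $(Cz)^n\eta^{n-2}B$. The sum of all these terms is at most $CBz^3\eta$. The terms of the same orders in $P_0$ and $B\rho_0^2$ are $O(Bz^3)$, and the terms of lower order cancel. This proves (\ref{hot}), and Theorem~\ref{T2}.

For Corollary~\ref{C1}, choose units with $\ell=1$ at the given $\mu$. By convexity, $\rho_\pm$ lie between the difference quotients of $P$ with increments $\pm t\eps$, for any $0<t<1$. Theorem~\ref{T1} gives
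\[
P=P_0-2\pi a\rho_0^2+a^2P_2+O(a^3\rho_0^2)\,.
\]
The second derivative of $P_0-2\pi a\rho_0^2$ is $O(\rho_0)$, uniformly in $z$. So these two terms contribute $\rho_0-4\pi a\rho_0\,\partial_\mu\rho_0+O(t\eps\rho_0)$. Since $P_2=\rho_0^2c_{10}(z)/\ell$ and $c_{10}$ is continuous on $[0,\infty]$, the remaining terms contribute $o(\eps)\rho_0/t$, uniformly in $z$. Letting first $\eps\to0$ and then $t\to0$ completes the proof. \qed

\end{document}
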